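\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Conditions}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{The $\Pi$-matrix and the Logarithmic Stiffness\\ of the Lorentz Mirror Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The stiffness, or Green--Kubo coefficient, of the Lorentz mirror model on a cylinder of even circumference $L$ is computed exactly at mirror density $8/9$. A graded version of the $\Pi$-matrix of the nested $O(N)$ Bethe ansatz solves the matrix difference equations for the stationary state. The stiffness is expressed by orthogonal polynomials for the weight $|s|e^{-|s|}$ and is proved to be $\frac1{2\pi}(\log L+\log\log L)+O(1)$. At this density this establishes the predicted logarithmic divergence, with the one-loop and two-loop coefficients of the $O(N)$ $\sigma$-model at $N=1$.
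\end{abstract}

\section{Introduction}

In the Lorentz mirror model \cite{RC} each vertex of the square lattice carries, independently with probability $p$, a two-sided mirror in one of the two diagonal positions, chosen with equal probability. Light rays run along the edges. For $p=1$ the rays are the interfaces of critical percolation. For $0<p<1$ they cross, and simulations show a diffusion coefficient which grows logarithmically \cite{ZKC,CW}. Jacobsen, Read and Saleur \cite{JRS} explained the logarithms of crossing loop models by the Goldstone phase of the $O(N)$ $\sigma$-model, continued to $N<2$. Nahum, Serna, Somoza and Ortu\~no \cite{NSSO} worked out the consequences for the mirror model, where $N=1$. The basic prediction is that the stiffness $\sigma$ at scale $L$ follows the flow \cite{BZ}
\[
\frac{d\sigma}{d\log L}=\frac{2-N}{2\pi}+\frac{2-N}{4\pi^2\sigma}+\dots
\]
and therefore diverges.

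Little is proved for $0<p<1$. Kozma and Sidoravicius \cite{KS} showed that a ray reaches distance $n$ with probability at least $1/(2n+1)$. There are bounds on the extent of the rays on cylinders \cite{Li,Ry}, and results on diffusion in high dimensions \cite{EGH}. Martins, Nienhuis and Rietman \cite{MNR} found that the model is integrable at $p=8/9$. The later Bethe ansatz studies of the logarithms (see \cite{GJS}) are not rigorous. To our knowledge the stiffness has not been shown to be unbounded for any density.

In this article we prove the prediction at $p=8/9$. Take a cylinder of even circumference $L$ and send a ray along a horizontal edge. The ray closes after winding $w$ times around the cylinder, and the stiffness is $\sigma_L=L\,\E\,w$. We find $\sigma_L$ for every even $L$ and show that
\begin{equation}\label{main}
\sigma_L=\frac1{2\pi}\left(\log L+\log\log L\right)+O(1).
\end{equation}
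Both terms agree with the flow above.

Our starting point is the $\Pi$-matrix of Babujian, Foerster and Karowski \cite{BFK}, which systematizes a construction of Tarasov \cite{Ta} (see also \cite{MR}). It is built from a corner entry of the monodromy matrix and intertwines the R-matrices of $O(N)$ and $O(N-2)$. We use it to remove a fermionic pair of states instead of a bosonic one. It then maps a constant product vector of $OSp(N|2)$ to a solution of $O(N)$ difference equations of very low degree. At $N=1$ this solution is the stationary state of the mirror model.

The existence of such a polynomial solution and its Pfaffian sum rule are due to Di Francesco and Zinn-Justin \cite{DZ} and Knutson and Zinn-Justin \cite{KZ}, following conjectures of de Gier and Nienhuis \cite{GN}. We derive what we need from $\Pi$. The windings of the rays are then obtained by applying one Yangian generator \cite{Dr}, and the low degree allows us to find the stiffness by interpolation. This last step follows the treatment of currents in the non-crossing model by de Gier, Nienhuis and Ponsaing \cite{GNP}.

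Section \ref{s2} defines the model, the R-matrix and the graded $\Pi$-matrix. In Section \ref{s3} we solve the difference equations and identify the stationary state. Section \ref{s4} contains the main results, Theorems \ref{TE} and \ref{TA}. The longer proofs are given in the appendices.

\section{General setting and the graded $\Pi$-matrix}\label{s2}

\subsection{The mirror model}

Let $L$ be even. We consider the cylinder $\mathbb Z_L\times\mathbb Z$ with columns $1,\dots,L$, and allow the probabilities to depend on the column. Fix real numbers $v$ and $z=(z_1,\dots,z_L)$ with $0<v-z_j<1$. A vertex in column $j$ carries a mirror $/$, a mirror $\backslash$ or no mirror, with probabilities
\begin{equation}\label{prob}
\frac{1-t}{n(t)},\quad\frac{t}{n(t)},\quad\frac{t(1-t)}{2n(t)},\qquad n(t)=(1+t)(1-t/2),\quad t=v-z_j .
\end{equation}
For $v=1/2$ and $z=0$ these are $4/9$, $4/9$, $1/9$.

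A row with mirrors $/\,\backslash\,/\,\backslash\cdots$ lets no ray pass. We call it a \emph{blocking row}. It has positive probability, so all rays are closed loops and the length of the loop through a given edge has an exponential tail.

The horizontal edges between the columns $L$ and $1$ form the \emph{seam}. The winding number $w(\gamma)$ of an oriented loop is the number of times it crosses the seam to the right, minus the number of times it crosses to the left. We define
\begin{itemize}
\item $Y(v;z)=\E\,w(\gamma)$, where $\gamma$ passes to the right through a given edge of the seam;
\item $X_j(z)=\E\,w(\gamma)$, where $\gamma$ passes upwards through a given edge of column $j$.
\end{itemize}
It will turn out that $X_j$ does not depend on $v$.

\begin{definition}
The stiffness at density $8/9$ is $\sigma_L=L\,Y(\frac12;0)$.
\end{definition}

\begin{remark}
Let $c_n\in\{0,\pm1\}$ be the horizontal velocity of the ray at step $n$, with $c_0=1$. Then $\sigma_L=\E\sum_nc_0c_n$, summed over one period. This is the Green--Kubo sum. Moreover, a loop $\gamma$ contributes $w(\gamma)^2$ to the sum of the winding numbers seen from all edges of the seam. Hence $\sigma_L$ is also the mean of $\sum_\gamma w(\gamma)^2$ per $L$ rows.
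\end{remark}

\subsection{The $O(N)$ R-matrix and link patterns}

Let $V=\mathbb C^N$, $C=\sum_ae_a\otimes e_a$ and $K=CC^{T}$, and let $P$ be the flip of $V\otimes V$. With $\rho=N/2-1$, the R-matrix of \cite{ZZ} in braid form is
\begin{equation}\label{R}
R(u)=P-\frac1u+\frac{K}{u-\rho}.
\end{equation}
On traceless symmetric tensors, antisymmetric tensors and $C$ its eigenvalues are
\[
R_+=1-\frac1u,\qquad R_-=-1-\frac1u,\qquad R_0=\frac{h(u)}{u(u-\rho)},\qquad h(u)=(u+1)(u+\rho).
\]
A subscript $i$ on a two-site operator means that it acts on the factors $i,i+1$. We write $u_{ij}=u_i-u_j$, and $s_i$ exchanges $u_i$ and $u_{i+1}$. The Yang--Baxter equation
\begin{equation}\label{YB}
R_1(a)R_2(a+b)R_1(b)=R_2(b)R_1(a+b)R_2(a)
\end{equation}
follows from the Brauer relations for $P$ and $K$ with loop weight $N$. The matrix $\tilde R=R/R_0$ satisfies $\tilde R(u)\tilde R(-u)=1$, and multiplying out gives
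\begin{equation}\label{cross}
\tilde R_1(a)\tilde R_2(a+\rho)\,(C\otimes x)=\frac{h(-a)}{h(a+\rho)}\;x\otimes C,\qquad x\in V.
\end{equation}

For even $m$ a \emph{link pattern} is a perfect matching of $1,\dots,m$. We identify it with the corresponding product of tensors $C$. Let $F$ be an antisymmetric matrix and let $F_j$ be its action on the factor $j$. We draw $F_j$ applied to a link pattern as an arrow on the link which ends at $j$, pointing towards $j$. The result is a \emph{marked pattern}. Reversing the arrow changes its sign.

For $N\ge m$ the link patterns and the marked patterns, the latter taken as linear functions of $F$, are linearly independent. The operators $P_i$ and $K_i$ act on them by attaching diagrams. A closed loop gives the factor $N$, or $0$ if it carries the arrow. Identities between patterns which are polynomial in $N$ may therefore be proved for large $N$ and used at $N=1$. There $\rho=-1/2$ and
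\begin{equation}\label{Rt}
\mathsf R(t):=\tilde R(-t/2)=\frac{(1-t)+tK+\frac12t(1-t)P}{n(t)} .
\end{equation}
This is the random vertex (\ref{prob}), with the west and south edges as inputs. Note that $\mathsf R(1)=K$.

\subsection{The matrix $\Pi$}

Let $\hat V=V\oplus\mathbb Cf\oplus\mathbb C\bar f$, where $V$ is even and $f,\bar f$ are odd. Let $\pi:\hat V\to V$ be the projection, and let $f^*,\bar f^*$ be the coordinates along $f,\bar f$. All tensor products are ordinary ones. We put
\begin{gather*}
\hat P(x\otimes y)=(-1)^{|x||y|}y\otimes x,\qquad \hat C=C+f\otimes\bar f-\bar f\otimes f,\\
b=C^T(\pi\otimes\pi)+\bar f^*\otimes f^*-f^*\otimes\bar f^*,\qquad \hat K=\hat C\,b .
\end{gather*}
The operators $\hat P$ and $\hat K$ satisfy the Brauer relations with loop weight $b(\hat C)=N-2$. So the $OSp(N|2)$ R-matrix
\[
\hat R(u)=\hat P-\frac1u+\frac{\hat K}{u-\rho+1}
\]
satisfies (\ref{YB}). The corner entry of its monodromy matrix is the operator
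\[
A_{1\dots m}(v)\,x=(\bar f^*\otimes1)\,\hat R_1(u_1-v)\cdots\hat R_m(u_m-v)\,(x\otimes\bar f),\qquad x\in\hat V^{\otimes m}.
\]
By (\ref{YB}) it intertwines the exchange of $u_i$ and $u_{i+1}$ by $\hat R_i(u_{i,i+1})$. The operators $A_{1\dots m}(v)$ commute for different $v$, because $\bar f\otimes\bar f$ and $\bar f^*\otimes\bar f^*$ are eigenvectors of $\hat R$ with the same eigenvalue.

\begin{definition}
The map $\Pi_{1\dots m}(u):\hat V^{\otimes m}\to V^{\otimes m}$ is defined by $\Pi_\emptyset=1$ and
\begin{equation}\label{Pi}
\Pi_{1\dots m}=(\pi\otimes\Pi_{2\dots m})\,A_{1\dots m}(u_1+1).
\end{equation}
\end{definition}

This is the recursion of \cite{BFK}, with the opposite shift because $\bar f$ is odd.

\begin{lemma}\label{LP}
The matrix $\Pi$ satisfies
\begin{itemize}
\item[(a)] $\Pi_{1\dots m}A_{1\dots m}(v)=\Pi_{1\dots m}$ for all $v$;
\item[(b)] $R_i(u_{i,i+1})\,\Pi_{1\dots m}(u)=\Pi_{1\dots m}(s_iu)\,\hat R_i(u_{i,i+1})$.
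\end{itemize}
\end{lemma}

\noindent The proof is given in Appendix \ref{aA}.

The reason for the fermionic pair is that the vector $\chi=f+\bar f$ is isotropic although $\pi\chi=0$. It satisfies
\begin{equation}\label{chi}
\hat R(u)\,\chi\otimes\chi=R_-(u)\,\chi\otimes\chi .
\end{equation}

\section{The matrix difference equations}\label{s3}

Let $m$ be even and $\eps^2=0$. We look for vectors $\Psi^\eps_m=\Psi_m+\eps\Theta_m$, where $\Psi_m(u)$ is a combination of link patterns and $\Theta_m(u)$ is a combination of marked patterns. Let $\tau$ move the first tensor factor to the last place.

\begin{condition}\label{cond}~
\begin{itemize}
\item[\textrm{(i)}] Exchange: $\Psi^\eps_m(s_iu)=\tilde R_i(u_{i,i+1})\,\Psi^\eps_m(u)$.
\item[\textrm{(ii)}] Difference equation:
\[
\Psi^\eps_m(u_2,\dots,u_m,u_1+N-1)=\tau\,(1-\eps F_1)\,\Psi^\eps_m(u_1,\dots,u_m).
\]
\item[\textrm{(iii)}] Reduction: $\Psi_0^\eps=1$, and for $u_{i+1}=u_i+\rho$
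\[
\Psi^\eps_m=\prod_{k<i}h(u_k-u_i)\prod_{k>i+1}h(u_{i+1}-u_k)\;C_{i,i+1}\,\Psi^\eps_{m-2}.
\]
Here $C_{i,i+1}$ inserts the link $(i,i+1)$, and $\Psi^\eps_{m-2}$ depends on the remaining variables.
\end{itemize}
\end{condition}

Let $\Omega_{ij}=P_{ij}-K_{ij}$, acting on the factors $i$ and $j$. We use the level one generator of the Yangian \cite{Dr},
\[
J(u)=\frac12\sum_{i<j}[F_i,\Omega_{ij}]-\sum_ju_jF_j .
\]

\begin{theorem}\label{TD}
The Conditions \ref{cond} are solved by
\begin{equation}\label{sol}
\Psi_m(u)=\prod_{i<j}(u_{ij}+\rho)\;\Pi_{1\dots m}(u)\,\chi^{\otimes m},\qquad\Theta_m(u)=J(u)\,\Psi_m(u).
\end{equation}
The coefficients of $\Psi_m$ and $\Theta_m$ are polynomials in $u$ and $N$. Their degrees in each $u_j$ are at most $m-2$ and $m-1$, respectively.
\end{theorem}

\noindent The proof is given in Appendix \ref{aB}.

\subsection{The stationary state}

From now on $N=1$ and $u=-z/2$, and we regard $\Psi^\eps_m$ as a function of $z$. The shift in (ii) vanishes, and the matrix in (i) is $\mathsf R_i(z_i-z_{i+1})$. We rescale each $\Psi^\eps_m$ by a constant such that (iii) reads
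\begin{equation}\label{red}
\Psi^\eps_m\big|_{z_{i+1}=z_i+1}=\prod_{k\ne i,i+1}(z_k-z_i+1)(z_k-z_i-2)\;C_{i,i+1}\Psi^\eps_{m-2}.
\end{equation}
Let $Z_m$ be the sum of the coefficients of $\Psi_m$. Put
\[
a(v)=\frac{2v}{1-v^2},\qquad M=\big(a(z_{ij})\big)_{i,j=1}^m .
\]
We recover the sum rule of \cite{DZ},
\begin{equation}\label{Z}
Z_m=\Pf(M/2)\prod_{i<j}\frac{1-z_{ij}^2}{z_{ij}}.
\end{equation}
Indeed, both sides are symmetric polynomials of degree at most $m-2$ in $z_1$. For the left side the symmetry holds because $\mathsf R$ preserves the sum of the coefficients. Both sides obey the recursion (\ref{red}), which fixes them at the $m-1$ points $z_1=z_j-1$.

Cut the cylinder between two rows. The lower half pairs the $L$ cut edges into a link pattern. Put a factor $1+\eps F$, with the arrow pointing to the right, on each crossing of the seam. The expectation of the resulting pattern has the form $\psi+\eps\theta$. Thus $\psi$ is the law of the link pattern, and $\theta$ records the mean windings of its links.

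\begin{proposition}\label{PS}
$\Psi^\eps_L(z)=Z_L(z)\,(\psi+\eps\theta)$.
\end{proposition}

\begin{proof}
Let $T^\eps(v)$ be the operator which adds one random row, with $1+\eps F$ on its seam edge. By (\ref{red}),
\[
\Psi^\eps_{L+2}(z,v-1,v)=c\,\Psi^\eps_L(z)\otimes C
\]
with a nonzero polynomial $c$. By (ii) we move the last point across the seam to the front, which produces the factor $1+\eps F_1$. By (i) we then move it through the $L$ columns. This gives
\begin{equation}\label{row}
\Psi^\eps_{L+2}(z,v,v-1)=c\,\mathsf R_L(v-z_L)\cdots\mathsf R_1(v-z_1)\,(1+\eps F_1)\,C_{1,L+2}\Psi^\eps_L(z).
\end{equation}
The right side is one row placed on $\Psi^\eps_L$, with its two horizontal ends left open at the points $L+1$ and $L+2$. The last exchange is $\mathsf R_{L+1}(1)=K_{L+1}$, which joins these ends. It leads back to $\Psi^\eps_{L+2}(z,v-1,v)$. Hence $T^\eps(v)\Psi^\eps_L=\Psi^\eps_L$.

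The vector $\psi+\eps\theta$ solves the same equation. A blocking row forgets the link pattern below it and closes any marked link. So the stochastic matrix $T^0$ has a unique stationary vector on link patterns, and it is a strict $\ell^1$-contraction on marked patterns. The solution is therefore determined by the sum of the coefficients of its $\eps^0$ part.
\end{proof}

\section{The stiffness}\label{s4}

For generic $z$ let $\alpha(v)$ and $\beta(v)$ be the unique functions of the form
\begin{equation}\label{ab}
\alpha(v)=1-\sum_{j=1}^L\alpha_j\,a(v-z_j),\qquad\beta(v)=v-\sum_{j=1}^L\beta_j\,a(v-z_j)
\end{equation}
which vanish at $v=z_1,\dots,z_L$. Let $\mathbf 1=(1,\dots,1)^T$, and regard $z$ as a column vector.

\begin{theorem}\label{TE}
For every even $L$ the mean winding numbers are
\[
X_j(z)=-\frac{\partial}{\partial z_j}\,\mathbf 1^TM^{-1}z,\qquad
Y(v;z)=\alpha(v-1)\,\beta(v)-\alpha(v)\,\beta(v-1).
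\]
\end{theorem}

\noindent The proof is given in Appendix \ref{aC}.

Let $d\nu=|s|e^{-|s|}ds$ on $\mathbb R$. Let $q$ be the polynomial of degree less than $L$ with $\int q\,r\,d\nu=r(0)$ for all polynomials $r$ of degree less than $L$. It is even.

\begin{corollary}\label{CH}
At density $8/9$ we have $\sigma_L=2L\,\beta(\frac12)\,\beta'(\frac12)$, where
\begin{equation}\label{beta}
\beta(v)=v-\int\frac{\sinh vs}{s}\,q(s)\,d\nu(s).
\end{equation}
\end{corollary}

\begin{proof}
We have $a(v)=\int\operatorname{sign}(s)\,e^{-|s|}e^{vs}ds$ for $|v|<1$. Write (\ref{ab}) and the interpolation conditions with divided differences, and let $z\to0$. Up to nonzero factors in the rows and columns, the matrix of the linear system tends to $(a^{(i+j)}(0))_{0\le i,j<L}$. This matrix consists of two off-diagonal blocks. Each is a moment matrix of $\nu$, so it is invertible.

Hence $\alpha$ and $\beta$ converge to the unique functions which differ from $1$ and $v$ by combinations of $a,a',\dots,a^{(L-1)}$ and are $O(v^L)$ at $0$. By the definition of $q$, these are $\beta'$ and $\beta$ from (\ref{beta}). Since $\beta$ is odd and $Y$ is continuous in $z$, the claim follows.
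\end{proof}

For example, $L=2$ gives $q=1/2$, $\beta=-v^3/(1-v^2)$ and $\sigma_2=22/27$. This value can be checked by listing the nine configurations of one row. For $L=4$ we have $q=(20-s^2)/28$ and $\sigma_4=740/729$.

\begin{theorem}\label{TA}
For the Lorentz mirror model at density $8/9$ and even $L\to\infty$,
\[
\sigma_L=\frac1{2\pi}\left(\log L+\log\log L\right)+O(1).
\]
\end{theorem}

\noindent The proof is given in Appendix \ref{aD}. The logarithm arises because the weight $e^{-|s|}$ is a borderline case: the limiting density of zeros of its orthogonal polynomials diverges logarithmically at the origin.

\section{Conclusion}

We used a graded $\Pi$-matrix to compute the stiffness of the Lorentz mirror model at its integrable density, and proved that it diverges as predicted by the Goldstone picture. The result concerns the density $8/9$ and the stiffness defined on cylinders. It does not cover other densities or the mean square displacement at a given time. It also does not decide whether all rays in the plane are closed. A version of $\Pi$ with boundaries may give access to the transmission probability of a strip, for which the same logarithm is expected.

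\appendix
\section*{Appendix}

\section{Proof of Lemma \ref{LP}}\label{aA}

We write $A=A_{1\dots m}$. The definition of $\hat R$ gives
\begin{align}
(\bar f^*\otimes\pi)\hat R(u)&=\pi\otimes\bar f^*-u^{-1}\,\bar f^*\otimes\pi,\label{A1}\\
(\bar f^*\otimes\bar f^*)\hat R(u)&=-(1+u^{-1})\,\bar f^*\otimes\bar f^*.\notag
\end{align}
The second formula at $u=-1$ shows that
\begin{equation}\label{A2}
(\bar f^*\otimes1)\,A(u_1+1)=0 .
\end{equation}
By (\ref{A1}), $(\pi\otimes1)A(v)$ differs from $\pi\otimes A_{2\dots m}(v)$ by a term which applies $\bar f^*$ to the first input. Hence
\begin{equation}\label{A3}
(\pi\otimes1)\,A(v)\,A(u_1+1)=\big(\pi\otimes A_{2\dots m}(v)\big)\,A(u_1+1).
\end{equation}

(a) Insert (\ref{Pi}), commute the two operators $A$, and use (\ref{A3}) and induction.

(b) Put $\ell=\bar f^*\otimes f^*$ and
\[
\Pi^{(2)}(u)=\pi\otimes\pi+\frac{C\,\ell}{u+\rho}.
\]
We have $\ell\hat P=-f^*\otimes\bar f^*$ and $\ell(\hat C)=-1$. With these, both $R(u)\Pi^{(2)}(u)$ and $\Pi^{(2)}(-u)\hat R(u)$ are found to equal
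\[
R(u)(\pi\otimes\pi)+\frac{1+u^{-1}}{u-\rho}\,C\,\ell .
\]
Now apply (\ref{Pi}) twice and use (\ref{A3}). This gives
\[
\Pi_{1\dots m}=(\pi\otimes\pi\otimes\Pi_{3\dots m})\,A(u_1+1)\,A(u_2+1).
\]
By (\ref{A2}) we may replace $\pi\otimes\pi$ by $\Pi^{(2)}(u_{12})$ in this formula. The product of the two operators $A$ is symmetric in its two arguments and intertwines $\hat R_1(u_{12})$. This proves (b) for $i=1$. For $i>1$ it follows from (\ref{Pi}) by induction. \ \rule{0.5em}{0.5em}

\section{Proof of Theorem \ref{TD}}\label{aB}

Let $N$ be a large integer and $\Phi_m=\Pi_{1\dots m}\chi^{\otimes m}$. Expanding (\ref{Pi}) into diagrams shows that $\Phi_m$ is a combination of link patterns. Its coefficients are polynomials in $N$ and in the quantities $1/(u_{ij}+1)$ and $1/(u_{ij}+\rho)$ with $i<j$.

\paragraph{Condition (i) for $\Psi$.}
Lemma \ref{LP}(b) and (\ref{chi}) give
\begin{equation}\label{B1}
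\Phi_m(s_iu)=(R/R_-)_i(u_{i,i+1})\,\Phi_m(u).
\end{equation}
Since $R_-/R_0=(\rho-u)/(\rho+u)$, this is (i) for $\Psi_m$. The matrix $R/R_-$ tends to $-P$ as $u\to\infty$.

\paragraph{The degrees.}
By (\ref{A1}) and $\pi\chi=0$,
\begin{equation}\label{B2}
\Phi_m=(\pi\otimes\Pi_{2\dots m})\,\hat R_1(u_{21}-1)\cdots\hat R_{m-1}(u_{m1}-1)\,\big(\chi^{\otimes(m-1)}\otimes\bar f\big).
\end{equation}
As a function of $u_1$ this has at most simple poles, at $u_{1j}=-1$ and $u_{1j}=-\rho$. It vanishes as $u_1\to\infty$, because $\hat R\to\hat P$ and $\pi\bar f=0$. There is no pole at $u_{12}=-1$. Indeed, the residue of $\hat R_1$ there is a multiple of the identity, and the first factor $\chi$ is then annihilated by $\pi$.

By (\ref{B1}) any pair $i<j$ can be moved to the first two places. The matrices needed for this are regular and invertible at a generic point of a hyperplane $u_{ij}=\mathrm{const}$. Hence the only poles of $\Phi_m$ are simple ones at $u_{ij}=-\rho$. Moving $u_i$ to the first place shows in the same way that $\Phi_m=O(1/u_i)$ as $u_i\to\infty$.

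So $\Psi_m$ is a polynomial in $u$ of degree at most $m-2$ in each variable. It is the quotient of a polynomial in $(u,N)$ by polynomials which are monic in one of the $u_i$. It is therefore also polynomial in $N$. The statements on $\Theta_m$ follow.

\paragraph{Condition (iii) for $\Psi$.}
The residue of the first factor $\hat R_1$ in (\ref{B2}) at $u_{12}=-\rho$ is $-\hat K_1$. Let $\chi^\flat=b(\chi\otimes\cdot)$. Then $\chi^\flat(\chi)=0$, $\chi^\flat(\bar f)=-1$ and
\[
(\chi^\flat\otimes1)\hat R(u)(\chi\otimes y)=\Big(\frac1{u-\rho+1}-1\Big)\,\chi^\flat(y)\,\chi .
\]
For $e\in V$, (\ref{A1}) and Lemma \ref{LP}(a) give $\Pi_{2\dots m}(e\otimes x)=e\otimes\Pi_{3\dots m}x$. Since $m$ is even, we obtain
\[
\operatorname*{Res}_{u_1=u_2-\rho}\Phi_m=\prod_{k\ge3}\Big(1+\frac1{u_{2k}}\Big)\;C\otimes\Phi_{m-2}.
\]
This is (iii) for $i=1$. The other cases follow from (i) and (\ref{cross}).

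\paragraph{Condition (ii) for $\Psi$.}
We use induction, starting from $\Psi_2=C$. Let $m\ge4$ and
\[
D=\tau^{-1}\Psi_m(u_2,\dots,u_m,u_1+2\rho+1)-\Psi_m(u_1,\dots,u_m).
\]
This vector satisfies (i) for $i\ge2$. Since $h(x)=h(-1-\rho-x)$, we have
\[
h(u_i+\rho-u_1-2\rho-1)=h(u_1-u_i).
\]
So (iii) and the induction hypothesis show that $D=0$ at $u_{i+1}=u_i+\rho$ for $i\ge2$. By (i), $D$ vanishes at $u_j=u_i+\rho$ for all $2\le i<j$. The degree bound then gives
\[
D=\prod_{2\le i<j}(u_{ij}+\rho)\;D_0(u_1).
\]
The vector $D_0$ satisfies (\ref{B1}) for $i\ge2$ and does not depend on $u_2,\dots,u_m$. Letting $u_{i,i+1}\to\infty$, we see that it is antisymmetric in the factors $2,\dots,m$. Every link pattern has a link among these factors, so it is annihilated by their antisymmetrizer. Hence $D_0=0$.

\paragraph{The conditions for $\Theta$.}
On two sites $\Omega$ has the eigenvalues $\Omega_+=1$, $\Omega_-=-1$ and $\Omega_0=-1-2\rho$. The operator $F_1+F_2$ commutes with $R$. The operator $F_1-F_2$ connects only the eigenspace $-$ with the eigenspaces $+$ and $0$. The relation
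\[
R(u_{12})J(u_1,u_2)=J(u_2,u_1)R(u_{12})
\]
therefore reduces to $(1-u)R_-=(1+u)R_+$ and $-(u+\rho)R_-=(u-\rho)R_0$, both of which hold. For more sites, the terms of $J$ which couple a third site to the pair $i,i+1$ commute with $R_i$. This proves (i).

Next we note that
\begin{equation}\label{B3}
[F_1,\Omega_{12}]\,C=(\Omega_0-\Omega_-)F_1C=-2\rho\,F_1C,
\end{equation}
and that $\Omega_{kj}+\Omega_{kl}$ annihilates a link $(j,l)$ not containing $k$. For $u_{i+1}=u_i+\rho$ it follows that $JC_{i,i+1}=C_{i,i+1}J$. This proves (iii).

Finally, moving the first site to the end and shifting $u_1$ by $2\rho+1$ changes $J$ by
\[
-\sum_{j>1}[F_1,\Omega_{1j}]-(2\rho+1)F_1 .
\]
By (\ref{B3}) this acts on every link pattern as $-F_1$, which proves (ii). \ \rule{0.5em}{0.5em}

\section{Proof of Theorem \ref{TE}}\label{aC}

A rotation by $180^\circ$ preserves both kinds of mirror. It reverses the order of the columns and the sign of the windings. By Proposition \ref{PS}, the upper half of the cylinder is therefore described by $(\Psi^\uparrow+\eps\Theta^\uparrow)/Z_L$. Here $\Psi^\uparrow$ and $-\Theta^\uparrow$ are the rotated pictures of $\Psi_L$ and $\Theta_L$ at $(z_L,\dots,z_1)$.

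Glue an upper and a lower pattern which carry one arrow in total. Let $\langle\cdot,\cdot\rangle_j$ be $0$ if the arrow is not on the loop through the point $j$. Otherwise let it be $\pm1$, according to whether the arrow agrees with the upward direction at $j$. The two halves are independent, so
\begin{equation}\label{C1}
Z_L^2\,X_j=\langle\Psi^\uparrow,\Theta_L\rangle_j+\langle\Theta^\uparrow,\Psi_L\rangle_j .
\end{equation}
Thus $X_j$ is a rational function of $z$. We call the $z_k$ with $k\ne j$ its \emph{spectators}. The functions $X_j$ have the following properties.

\begin{itemize}
\item[(a)] $Z_L^2X_j$ is a polynomial of degree at most $2L-3$ in each spectator.
\item[(b)] $X_j$ is symmetric in its spectators, and a cyclic shift of the variables permutes the $X_j$ cyclically.
\item[(c)] If two spectators differ by $1$, then $X_j$ equals the corresponding function for $L-2$ columns, with these two omitted.
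\item[(d)] $\sum_jX_j=0$.
\end{itemize}

Property (a) follows from Theorem \ref{TD}. The cyclic covariance in (b) is the rotation symmetry of the cylinder. If $j\ne i,i+1$, the operators $P_i$ and $K_i$ may be moved from one side of $\langle\cdot,\cdot\rangle_j$ to the other. Exchanging $z_i$ and $z_{i+1}$ multiplies the lower vector by $\mathsf R_i(z_{i,i+1})$ and the upper one by its inverse. This proves (b).

For (c) it suffices to take $z_{i+1}=z_i+1$, where the lower vector reduces by (\ref{red}). The upper vector is contracted with the link $(i,i+1)$. By (i) and $\mathsf R(1)=K$, this contraction reduces with the same factor, and so does $Z_L$. Property (d) holds because every loop crosses the cut equally often in both directions.

\paragraph{The candidate.}
Put $\mathcal K_L=\mathbf 1^TM^{-1}z$. We show that the functions $-\partial_j\mathcal K_L$ also have the properties (a)--(d).

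The function $\mathcal K_L$ is symmetric. It is translation invariant, because $\mathbf 1^TM^{-1}\mathbf 1=0$. This gives (b) and (d).

If two variables $v,v'$ are added, the Schur complement formula gives
\begin{equation}\label{C2}
\mathcal K_{L+2}(z,v,v')=\mathcal K_L(z)+\frac{\alpha(v')\beta(v)-\alpha(v)\beta(v')}{a(v-v')-\sum_{k,l}a(v-z_k)(M^{-1})_{kl}\,a(z_l-v')}.
\end{equation}
The denominator has a pole at $v-v'=\pm1$. This gives (c).

Up to a sign, $\mathcal K_L\Pf M$ is the Pfaffian of $M$ bordered by the vectors $\mathbf 1$ and $z$. By (\ref{Z}), $G=\mathcal K_LZ_L$ is then a polynomial of degree at most $L$ in each $z_k$. Let $M'$ be $M$ with the index $k$ omitted, bordered by $\mathbf 1$. As $z_k\to\infty$, the leading term of the first bordered Pfaffian is $\pm z_k\Pf M'$, and that of $\Pf M$ is $\pm2z_k^{-1}\Pf M'$. So the coefficient of $z_k^L$ in $G$ is a constant multiple of the coefficient of $z_k^{L-2}$ in $Z_L$. For $k\ne j$ the terms $z_k^{2L-2}$ therefore cancel in
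\[
Z_L^2\,\partial_j\mathcal K_L=Z_L\,\partial_jG-G\,\partial_jZ_L .
\]
This gives (a).

\paragraph{Uniqueness.}
For $L=2$ we have $\Psi_2=C$ and $\Theta_2=\frac12(1+z_{12})F_1C$. Then (\ref{C1}) gives $X_1=z_{12}$, and $\mathcal K_2=\frac12(1-z_{12}^2)$. So the formula for $X_j$ holds.

Let $L\ge4$ and $\Delta_j=Z_L^2(X_j+\partial_j\mathcal K_L)$. By induction, (c) and (a),
\[
\Delta_j=r_j\prod_{\substack{k<l\\k,l\ne j}}(1-z_{kl}^2),
\]
where $r_j$ is a polynomial of degree at most one in each spectator. Set $z_2=z_1\pm1$. Then $\Delta_j=0$ for $j\ge3$, and (d) becomes
\[
r_1\prod_{k\ge3}(1-z_{2k}^2)+r_2\prod_{k\ge3}(1-z_{1k}^2)=0 .
\]
The factors $1-z_{13}^2$ and $1-z_{23}^2$ have no common root in $z_3$. So the first of them divides $r_1$, which has degree at most one in $z_3$. Hence $r_1=0$ at both points $z_2=z_1\pm1$. As $r_1$ has degree at most one in $z_2$, it vanishes identically. By (b), $X_j=-\partial_j\mathcal K_L$ for all $j$.

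\paragraph{The formula for $Y$.}
Apply (\ref{C1}) to $L+2$ columns with the variables $(z,v,v-1)$ and $j=L+1$. The lower vector is the open row (\ref{row}). The upper vector reduces by (\ref{red}), with the same factor $c$, and its new link closes this row. Passing upwards at $L+1$ means passing to the right through the seam edge of the row. Since $Z_{L+2}=cZ_L$, we get
\[
Y(v;z)=X_{L+1}(z,v,v-1)=-\partial_v\mathcal K_{L+2}(z,v,v')\big|_{v'=v-1}.
\]
The denominator in (\ref{C2}) is $1/(1-v+v')$ plus terms which are regular at $v-v'=1$. This gives the stated formula. \ \rule{0.5em}{0.5em}

\section{Proof of Theorem \ref{TA}}\label{aD}

We use the Riemann--Hilbert method for orthogonal polynomials \cite{FIK,DKMVZ}. The weight $e^{-|s|}$ was treated in \cite{KM}, and a factor $|s|$ in an analytic weight in \cite{KV}. Here both singularities occur at the origin, and we give the local analysis there in detail. Constants in the error terms do not depend on $L$.

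\subsection{Reduction to three quantities}

Put $k=L-1$, which is odd, and $B=\pi k$. Define $\Lambda>e$ and $\kappa$ by
\[
\Lambda=k\log\Lambda,\qquad\kappa=\log\Lambda=\log L+\log\log L+O(1).
\]
Let $p_j$ be the monic orthogonal polynomials for $\omega(x)=|x|e^{-B|x|}$. With $\mathcal Cf(x)=\frac1{2\pi i}\int\frac{f(y)\,dy}{y-x}$ put
\[
\Gamma=\begin{pmatrix}p_k&\mathcal C(p_k\omega)\\ \tilde p&\mathcal C(\tilde p\,\omega)\end{pmatrix},\qquad\tilde p=-\frac{2\pi i\,p_{k-1}}{\|p_{k-1}\|^2}.
\]
This matrix is analytic off $\mathbb R$ and locally bounded. It satisfies $\Gamma_+=\Gamma_-\left(\begin{smallmatrix}1&\omega\\0&1\end{smallmatrix}\right)$ on $\mathbb R$, and $\Gamma x^{-k\sigma_3}\to1$ at infinity, where $\sigma_3=\operatorname{diag}(1,-1)$.

The Christoffel--Darboux formula gives $q(Bx)=B^{-2}c\,p_k(x)/x$, with $c=-\Gamma_{21}(0)/2\pi i$. By Corollary \ref{CH}, $\beta'(\frac12)=-cI_1$ and $\beta(\frac12)=-cI_2/B$, where
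\[
I_n=\int\Big(e^{By/2}-\sum_{j<n}\frac{(By/2)^j}{j!}\Big)\frac{p_k(y)\,\omega(y)}{y^n}\,dy .
\]
Therefore
\begin{equation}\label{D1}
\sigma_L=2L\,c^2I_1I_2/B .
\end{equation}
For $n=1,2$ we also have
\begin{equation}\label{D2}
I_n=\int_1^\infty e^{Bx/2}\,\Gamma_{11}\,\omega\,\frac{dx}{x^n}-\int_{1-i\infty}^{1+i\infty}e^{Bx/2}\,\Gamma_{12}\,\frac{dx}{x^n}.
\end{equation}
To see this, insert the Cauchy integral for $\Gamma_{12}$ and close the vertical line to the left.

\subsection{The parametrices}

The equilibrium density is $\pi^{-1}\operatorname{arccosh}(1/|y|)$ on $[-1,1]$. Let $g(x)$ be the integral of $\log(x-y)$ against it, so that $g'(x)=\arcsin(1/x)$. Put $l=-2-2\log2$. For $\re x>0$,
\[
g(x)-\frac l2=\frac{\pi x}2-\varphi(x),\qquad\varphi(x)=\int_1^x\arccos\frac1y\,dy .
\]
For $\re x<0$ put $\varphi(x)=\varphi(-x)$. We have $\varphi>0$ on $(1,\infty)$ and $\re\varphi=0$ on $(0,1]$. Since $\re g$ increases with $|\im x|$, we have $\re\varphi<0$ for $0<|\re x|\le1$ and $\im x\ne0$. Let $[x]=\pm x$ for $\pm\re x>0$.

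Fix a small $\delta>0$. Open lenses around $(-1,0)$ and $(0,1)$, whose lips lie on the diagonals for $|x|<\delta$. Define
\begin{equation}\label{D3}
S=e^{-kl\sigma_3/2}\,\Gamma\,e^{-k(g-l/2)\sigma_3}\begin{pmatrix}1&0\\ \mp e^{2k\varphi}/[x]&1\end{pmatrix}
\end{equation}
in the upper and lower parts of the lenses. Elsewhere the last factor is omitted. Then $S\to1$ at infinity. Its jumps on $(-1,1)$, on the lips and on the rest of $\mathbb R$ are, respectively,
\[
\begin{pmatrix}0&|x|\\-1/|x|&0\end{pmatrix},\qquad\begin{pmatrix}1&0\\e^{2k\varphi}/[x]&1\end{pmatrix},\qquad\begin{pmatrix}1&|x|e^{-2k\varphi}\\0&1\end{pmatrix}.
\]
The first jump alone is solved by
\[
S_\infty=2^{-\sigma_3/2}\begin{pmatrix}\frac{d+d^{-1}}2&\frac{d-d^{-1}}{2i}\\[2pt]-\frac{d-d^{-1}}{2i}&\frac{d+d^{-1}}2\end{pmatrix}\Big(\frac{x}{x+\sqrt{x^2-1}}\Big)^{-\sigma_3/2},\qquad d=\Big(\frac{x-1}{x+1}\Big)^{1/4}.
\]
Near $\pm1$ the weight is analytic and positive, and $\varphi(x)\sim\frac{2\sqrt2}3(x-1)^{3/2}$ at $1$. In the discs $|x\mp1|<\delta$ we therefore use the usual Airy parametrices \cite{DKMVZ,KV}. They have the same jumps as $S$, and on the boundary circles they match $S_\infty$ up to $1+O(1/k)$.

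Near the origin put $\zeta=\Lambda x$, and $\mu=(\pm i)^ke^{\mp i\zeta}$ for $\pm\im x>0$. There
\[
g-\frac l2=\pm\frac{i\pi}2\mp ix\Big(1+\log\frac2{\mp ix}\Big)+O(x^3).
\]
Since $\log(1/|x|)=\kappa-\log|\zeta|$ and $kx=\zeta/\kappa$, we obtain for $|x|<\delta$
\begin{equation}\label{D4}
e^{k(g-l/2)}=\mu e^{\eta},\qquad e^{2k\varphi}=\mu^{-2}e^{\eta'},\qquad\eta,\eta'=O\Big(\frac{|\zeta|\,(1+|\log|\zeta||)}{\kappa}\Big).
\end{equation}
The same expansion shows that $|e^{2k\varphi}|\le e^{-c_0|\zeta|/\kappa}$ on the lips, for some $c_0>0$.

Let $J_n$ be the Bessel functions and $H_n^+,H_n^-$ the Hankel functions of the first and second kind. The matrix
\[
\mathcal B(\zeta)=\begin{pmatrix}J_0(\zeta)&\pm\frac12\zeta H_0^\pm(\zeta)\\J_1(\zeta)&\pm\frac12\zeta H_1^\pm(\zeta)\end{pmatrix},\qquad\pm\im\zeta>0,
\]
is locally bounded, has determinant $-i/\pi$, and has the jump $\left(\begin{smallmatrix}1&|\zeta|\\0&1\end{smallmatrix}\right)$ on $\mathbb R$. Define $\tilde S$ by (\ref{D3}), with $e^{-kl\sigma_3/2}\Gamma$, $e^{k(g-l/2)}$ and $e^{2k\varphi}$ replaced by $\mathcal B(\zeta)\Lambda^{\sigma_3/2}$, $\mu$ and $\mu^{-2}$. It has the same jump as $S$ on the real axis.

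The asymptotic expansions of the Hankel functions give $\tilde S=(1+O(1/\zeta))\tilde S_\infty$ for $|\zeta|\ge1$. Here
\[
\tilde S_\infty=\frac1{\sqrt{2\pi}}\begin{pmatrix}1&1\\i&-i\end{pmatrix}(-ix)^{-\sigma_3/2}\,i^{-k\sigma_3}\qquad(\im x>0),
\]
continued to $\im x<0$ with the jump of $S_\infty$. The matrix $E=S_\infty\tilde S_\infty^{-1}$ has no jump and is bounded. So it is analytic in $|x|<\delta$, and $E$ and $E^{-1}$ are bounded uniformly in $k$. Using $d_+(0)=e^{i\pi/4}$ and the fact that $k$ is odd, we find
\begin{equation}\label{D5}
E(0)\binom10=-i^k\sqrt{2\pi}\,\binom01 .
\end{equation}

\subsection{The error term}

Define
\[
\mathcal E=\begin{cases}e^{-kl\sigma_3/2}\,\Gamma\,\big(E\,\mathcal B\,\Lambda^{\sigma_3/2}\big)^{-1}&\text{for }|\zeta|<1,\\ S\,(E\tilde S)^{-1}&\text{for }|\zeta|>1,\ |x|<\delta .\end{cases}
\]
In the discs at $\pm1$ let $\mathcal E$ be $S$ times the inverse of the Airy parametrix, and elsewhere let $\mathcal E=SS_\infty^{-1}$. We write the jump of $\mathcal E$ as $1+W$ and estimate $W$.

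\begin{itemize}
\item On the segment $-1<\zeta<1$, $W=O\big(|\zeta|(1-e^{-B|x|})\big)=O(\zeta^2/\kappa)$.
\item On the circle $|\zeta|=1$, $W=O(1/\kappa)$ by (\ref{D4}).
\item On the lips between $|\zeta|=1$ and $|x|=\delta$, the second column of $\tilde S$ is $O(|x|^{1/2})$. Hence $W=O(|e^{2k\varphi}-\mu^{-2}|)$. By (\ref{D4}) this is $O(\kappa^{-1}e^{-|\zeta|/2})$ for $|\zeta|\le\kappa^2$. For $|\zeta|\ge\kappa^2$ it is $O(e^{-c_0|\zeta|/\kappa})$.
\item On the three circles of radius $\delta$, $W=O(1/k)$. Their length in the variable $\zeta$ is $O(\Lambda)$.
\item On the rest of the contour $W$ is exponentially small in $k$, and it decays exponentially at infinity.
\end{itemize}

In the variable $\zeta$, the norms of $W$ in $L^2$ and $L^\infty$, and of $W/\zeta$ in $L^1$ and $L^2$, are therefore all $O(1/\kappa)$. The contour may be taken to consist of a fixed number of segments, rays and circles, so its Cauchy operator is bounded on $L^2$ uniformly in $k$. The Neumann series gives $\|\mathcal E_--1\|_{L^2}=O(1/\kappa)$. From $\mathcal E=1+\mathcal C(\mathcal E_-W)$ we obtain
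\begin{equation}\label{D6}
\mathcal E(x)=1+O(1/\kappa)\qquad\text{for }x=0\text{ and uniformly for }|x|\ge2\delta .
\end{equation}
Near the contour we use here, as usual, that the jumps are analytic and the contour can be moved.

\subsection{Evaluation}

The first column of $\mathcal B(0)$ is $(1,0)^T$. So (\ref{D5}) and (\ref{D6}) give
\begin{equation}\label{D7}
c^2=\frac{\Lambda}{2\pi}\,e^{-kl}\,\big(1+O(1/\kappa)\big).
\end{equation}

In (\ref{D2}), the parts with $|x-1|\ge\delta$ have integrands $O(e^{kl/2-k|\re\varphi|})$. They are exponentially small compared with $e^{kl/2}$. For $|x-1|<\delta$ put
\[
\xi=(3k\varphi/2)^{2/3}=2^{1/3}k^{2/3}(x-1)\big(1+O(x-1)\big).
\]
The Airy parametrix and (\ref{D6}) give
\[
e^{-Bx/2}\,\Gamma_{11}=e^{kl/2}\sqrt\pi\,2^{-1/6}k^{1/6}\Big(\Ai(\xi)\big(1+O(\kappa^{-1}+|x-1|)\big)+O(k^{-1/3})\Ai'(\xi)\Big).
\]
On the line $\re x=1$ the same formula holds for $e^{Bx/2}\Gamma_{12}$. There $\Ai(\xi)$ is replaced by $\mp j^{\mp1}\Ai(j^{\mp1}\xi)$ for $\pm\im x>0$, with $j=e^{2\pi i/3}$.

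The real half-line and the two halves of the vertical line in (\ref{D2}) each contribute $\int_0^\infty\Ai=1/3$. Since $dx\simeq2^{-1/3}k^{-2/3}d\xi$, we obtain
\begin{equation}\label{D8}
I_n=e^{kl/2}\sqrt{\frac\pi{2k}}\,\big(1+O(1/\kappa)\big),\qquad n=1,2 .
\end{equation}
Inserting (\ref{D7}) and (\ref{D8}) into (\ref{D1}) gives
\[
\sigma_L=\frac{2L}{\pi k}\cdot\frac{k\kappa}{2\pi}\cdot\frac{\pi}{2k}\,\big(1+O(1/\kappa)\big)=\frac\kappa{2\pi}+O(1).\quad\rule{0.5em}{0.5em}
\]

\end{document}
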